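\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\G}{\mathcal{G}}
\DeclareMathOperator{\pr}{pr}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\title[Measurable Hall's theorem without uniformity]{Measurable Hall's theorem without uniformity and a counterexample to Gardner's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that, in a measure-preserving action of a countable amenable group, two measurable sets are measurably equidecomposable a.e.\ if and only if they satisfy Hall's condition and a parity condition. No equidistribution is assumed. For finitely generated abelian groups, the parity condition is redundant exactly when the rank is at most one. We then disprove Gardner's conjecture in every dimension: there are compact subsets of $\R^n$ which are equidecomposable by translations, but are not equidecomposable with measurable pieces by any isometries.
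\end{abstract}

\maketitle

\section{Introduction}

Laczkovich \cite{L90} solved Tarski's circle squaring problem by cutting a disk into finitely many pieces and translating them to form a square. His pieces come from Hall's marriage theorem and the axiom of choice. Much later, Grabowski, M\'ath\'e and Pikhurko \cite{GMP} made the pieces measurable, and Marks and Unger \cite{MU} made them Borel.

Already in 1991, Gardner \cite[Conjecture 6]{G} had proposed a general principle behind such results. He conjectured that if two bounded measurable subsets of $\R^n$ are equidecomposable under an amenable group of isometries, then they are equidecomposable with measurable pieces. The second equidecomposition may use arbitrary isometries.

Cie\'sla and Sabok \cite{CS} proved a measurable Hall theorem for free probability measure preserving (pmp) actions of finitely generated abelian groups $\Gamma$. It applies to \emph{$\Gamma$-uniform} sets, that is, sets which occupy a fixed positive proportion of all large boxes in the orbits. Bowen, Kun and Sabok \cite{BKS2} extended it, still for uniform sets, to all finitely generated amenable groups that do not have the infinite dihedral group as a quotient by a finite subgroup. In \cite{BKS1} the same authors reduced the existence of measurable perfect matchings in hyperfinite bipartite graphs to the two-ended case.

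In the other direction, Kun \cite{K}, building on \cite{L88}, found two intervals which are equidecomposable under an amenable group containing reflections, but not measurably so under that group. These intervals are translates of each other, so Gardner's conjecture remained open.

In this paper we determine what replaces uniformity, and we settle the conjecture.

\begin{definition}
Let $\Gamma\curvearrowright(X,\mu)$ be a pmp action of a countable group on a standard probability space, and let $A,B\subseteq X$ be measurable. For a finite $S\subseteq\Gamma$, let $G_S$ be the bipartite graph on the disjoint union of $A$ and $B$ in which $a$ is joined to $b$ if $b\in Sa$.

The pair $A,B$ satisfies the \emph{Hall condition} if for some $S$, in a.e.\ component of $G_S$, every finite set $F$ of vertices on one side has at least $|F|$ neighbours. It satisfies the \emph{parity condition} if for some $S$ there is a measurable set of edges of $G_S$ in which a.e.\ vertex has odd degree.
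\end{definition}

By the Hall--Rado theorem, the Hall condition says that $A$ and $B$ are equidecomposable a.e.\ with arbitrary pieces.

\begin{theorem}\label{hall}
Let $\Gamma\curvearrowright(X,\mu)$ be a pmp action of a countable amenable group, and let $A,B\subseteq X$ be measurable. The following are equivalent:
\begin{enumerate}
\item $A,B$ satisfy the Hall condition and the parity condition,
\item $A$ and $B$ are $\Gamma$-equidecomposable a.e.\ with measurable pieces.
\end{enumerate}
Moreover, \textup{(2)} holds whenever some $S$ witnesses the Hall condition and one can measurably choose an end in a.e.\ two-ended component of $G_S$.
\end{theorem}

The last assertion contains the theorem of \cite{CS} and the positive part of its extension in \cite{BKS2}, as explained in Section \ref{sec:hall}. For abelian groups we can say exactly when uniformity may simply be deleted.

\begin{theorem}\label{abelian}
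Let $\Gamma$ be a finitely generated abelian group. The Hall condition implies measurable equidecomposability a.e., for all free pmp actions of $\Gamma$ and all pairs of measurable sets, if and only if $\Gamma$ has rank at most $1$.
\end{theorem}

Our main result is that the parity obstruction can withstand all isometries of a Euclidean space at once.

\begin{theorem}\label{gardner}
For every $n\geq1$ there are compact sets $A,B\subseteq\R^n$ such that:
\begin{enumerate}
\item $A$ and $B$ are equidecomposable by translations,
\item two disjoint copies of $A$ and two disjoint copies of $B$ are equidecomposable by translations with Borel pieces,
\item $A$ and $B$ are not equidecomposable by isometries with Lebesgue measurable pieces, even after removing null sets.
\end{enumerate}
\end{theorem}

Thus Gardner's conjecture fails in every dimension, already for abelian groups and compact sets. By (2) and (3), the cancellation law fails in $\R^n$ for both Borel and measurable equidecomposability.

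\medskip

The basic obstruction goes back to Laczkovich \cite{L88}: it is a family of bi-infinite paths with no measurable orientation. The difficulty is that a new isometry may create shortcuts between the paths, and there are uncountably many isometries to defeat. We build countably many blocks of paths so that every finite set of isometries creates no shortcuts in at least one block.

The paths are twisted contours of the trees formed by an interval translation map whose attractor has very small dimension. Interval translation maps with Cantor attractors were found by Boshernitzan and Kornfeld \cite{BK}, and their renormalization was studied in \cite{BT,Br}. Our map is of this kind, and we prove all that we need about it. The small dimension leaves room to separate the paths in three rationally independent directions, and to put the blocks in general position.

The proof of Theorem \ref{hall} relies on \cite{BKS1} for one-ended components, and our contribution there is the two-ended case. The proof of Theorem \ref{gardner}, in Sections \ref{sec:itm}--\ref{sec:gardner}, uses only Lemma \ref{paths} from the earlier sections.

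We do not know how Theorem \ref{abelian} extends beyond abelian groups.

\begin{question}
Does every one-ended finitely generated amenable group have a free pmp action in which the Hall condition does not imply the parity condition?
\end{question}

\section{Fractional matchings and parity}

We freely discard invariant null sets, so measurable objects may be assumed Borel. If $\Gamma$ is amenable, then $G_S$ is a measure-preserving graph of bounded degree which is hyperfinite a.e.\ \cite{OW}. We use the following standard facts about such graphs and their Borel subgraphs (see \cite{KM,BKS1}).
\begin{itemize}
\item A.e.\ component has at most two ends, and an acyclic such graph has average degree at most $2$.
\item Every Borel family of finite connected sets has a maximal disjoint subfamily which is Borel.
\item The infinite components from which one can measurably select a nonempty finite subset form a null set.
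\end{itemize}

A \emph{fractional perfect matching} is a function from the edges to $[0,1]$ whose sum at every vertex is $1$. Part (a) below is implicit in \cite{W,L96,CS} for group actions.

\begin{theorem}[{\cite[Section 2 and Theorem 1.1]{BKS1}}]\label{bks}
Let $G$ be a locally finite hyperfinite bipartite pmp graph.
\begin{itemize}
\item[(a)] If $G$ has a perfect matching, then it has a measurable fractional perfect matching.
\item[(b)] If $G$ is one-ended and has an everywhere positive measurable fractional perfect matching, then it has a measurable perfect matching a.e.
\end{itemize}
\end{theorem}

The next observation also comes from \cite{BKS1}.

\begin{lemma}\label{half}
If $\Gamma$ is amenable and $S$ witnesses the Hall condition, then $G_S$ has a.e.\ a measurable fractional perfect matching $\tau$ with values in $\{0,\frac12,1\}$ whose edges of value $\frac12$ form disjoint bi-infinite paths.
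\end{lemma}

\begin{proof}
The measurable fractional perfect matchings form a nonempty weakly compact convex subset of $L^2$. Take an extreme point $\tau$. The edges with $0<\tau<1$ form an acyclic graph a.e., since otherwise we could perturb $\tau$ in both directions along a family of disjoint even cycles. This graph has no leaves and has average degree at most $2$, so it is a union of bi-infinite paths. On each path the values alternate between some $t$ and $1-t$. If $t\neq\frac12$, round them to the nearest integer.
\end{proof}

The following lemma is how we rule out measurable equidecompositions. For $2$-regular graphs, a related statement is proved differently in \cite{K}.

\begin{lemma}\label{paths}
Let $\G$ be a locally finite Borel graph, $\varphi:A\to B$ a Borel bijection, and $\pi$ a finite-to-one Borel map from the disjoint union of $A$ and $B$ to the vertices of $\G$. Suppose the distance from $\pi(a)$ to $\pi(\varphi(a))$ is bounded. Then there is a Borel set of edges in which every vertex $v$ has degree congruent to $|\pi^{-1}(v)|$ modulo $2$.
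\end{lemma}

\begin{proof}
For each $a$ choose, in a Borel way, a shortest path from $\pi(a)$ to $\pi(\varphi(a))$. Each edge lies on finitely many of these paths. Take the edges that lie on an odd number of them.
\end{proof}

\section{Hall's theorem}\label{sec:hall}

\begin{proof}[Proof of Theorem \ref{hall}]
A measurable equidecomposition is a measurable perfect matching of some $G_S$, so (2) implies (1).

Conversely, let $S$ witness both conditions, put $G=G_S$, and let $E$ be a measurable set of edges with odd degrees. Take $\tau$ from Lemma \ref{half} and call its bi-infinite paths \emph{lines}. We find a measurable bijection from $A$ to $B$ a.e.\ which moves points by at most $3$ in $G$. This gives (2), with group elements from $SS^{-1}S$. On components without lines, including all finite components, $\tau$ is already a perfect matching.

\emph{One-ended components.} Let $d$ bound the number of vertices at distance $2$ from any vertex. For $b,b'\in B$ at distance $2$ put $P(b,b')=1/(d+1)$. Choose $P(b,b)>0$ so that the rows of $P$ sum to $1$, and let all other entries be zero. As $P$ is symmetric,
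$$\tau'(a,b')=\sum_b\tau(a,b)P(b,b')$$
is a fractional perfect matching. Its support contains $G$ and joins only vertices at distance at most $3$ in $G$. Hence the support has the same components and ends as $G$, and Theorem \ref{bks}(b) applies to it.

\emph{Two-ended components.} A \emph{cut} is a finite connected set separating the two ends. A maximal Borel family of disjoint cuts is ordered like $\Z$, up to reversal, in a.e.\ such component, since an extreme cut would be a finite selection. If both tails of a line converged to the same end, then the extreme cut meeting it would select a finite subset of the line. So a.e.\ line joins the two ends and meets every cut. In particular, the number $m$ of lines in a component is finite.

Suppose $m$ is odd. Let $U$ be a subset of the component which has finite edge boundary $\partial U$ and contains exactly one end. Put
$$\phi(U)=\sum_{e\in\partial U}\pm\tau(e),\qquad \nu(U)=|E\cap\partial U|+\phi(U),$$
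where the sign is $+$ if the endpoint of $e$ in $A$ belongs to $U$. Adding one vertex to $U$ changes each of the two terms of $\nu(U)$ by an odd integer. Thus $\nu(U)$ modulo $2$ depends only on the end contained in $U$. Every line has an odd number of edges in $\partial U$, so $\phi(U)\in\frac12+\Z$. Passing to the complement of $U$ changes $\nu$ by the odd integer $2\phi(U)$. Therefore exactly one end has $\nu\equiv\frac12\pmod 2$.

Orient all lines towards that end. The edges of lines directed from $A$ to $B$, together with the edges where $\tau=1$, form a perfect matching. We use $E$ only for this choice of an end, so the last assertion of the theorem will follow as well.

Suppose $m>0$ is even. A \emph{gate} is a cut which meets each line in a subpath with at least two vertices. Every cut can be enlarged to a gate. Take a maximal Borel family of disjoint gates. They are again ordered like $\Z$, and each line visits them in order. In each gate mark one vertex of $A$ on each line.

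In each gap between consecutive gates, orient the $m$ segments between the marks so that half of them point to each end. We can arrange measurably that the choices in consecutive gaps differ on at most two lines. To do so, choose arbitrarily on a maximal Borel set of gaps at mutual distance at least $m$, and interpolate on the finite stretches between them by one exchange at a time.

Take again the edges directed from $A$ to $B$ and the edges where $\tau=1$. Every vertex now has exactly one partner, except that in some gates one marked vertex has two partners and another has none. Join these two vertices by a simple path in the gate, and let $a_0,\dots,a_k$ be its vertices in $A$, where $a_0$ has two partners. For each $i<k$, hand one of the original partners of $a_i$ to $a_{i+1}$. The gates are disjoint, so this gives the required bijection.
\end{proof}

Suppose that $\Gamma$ is finitely generated, the action is free, and $A,B$ are uniform in the sense of \cite{CS} or \cite{BKS2}. Then every point is within bounded distance of both sets. So for large $S$, the part of $G_S$ in a.e.\ orbit is connected and quasi-isometric to $\Gamma$. If $\Gamma$ is finite or one-ended, there are no two-ended components. If $\Gamma$ maps onto $\Z$ with finite kernel, we choose the end in the positive direction. This recovers the earlier theorems.

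\section{Paths in $\Z^2$}

\begin{proof}[Proof of Theorem \ref{abelian}]
In rank $0$ all components of $G_S$ are finite. Let $\Gamma=\Z\times\Delta$ with $\Delta$ finite. A.e.\ infinite component of $G_S$ is unbounded in both directions of $\Z$, as otherwise we could select a finite subset of it. So a.e.\ two-ended component has exactly one end in the positive direction. In both cases Theorem \ref{hall} applies.

For higher rank we use the Peano curve. Write $\Z_3$ for the $3$-adic integers. Let $\Z^2$ act on the compact group $X_0=\Z_3^2\times\Z/2\Z$, with Haar measure, by
$$(a,b)\cdot(u,v,\varepsilon)=(u+a,v+b,\varepsilon+a+b).$$
This action is free. For $u,v\in3^k\Z_3$, call $\{0,\dots,3^k-1\}^2\cdot(u,v,\varepsilon)$ a \emph{$k$-square of type $\varepsilon$}. The $k$-squares partition $X_0$. Each $(k+1)$-square consists of nine $k$-squares whose types alternate as on a chessboard, and the corner ones have the type of the large square.

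We define recursively a Hamiltonian path in each $k$-square. It joins the lower left and upper right corners in type $0$, and the other two corners in type $1$. In a $(k+1)$-square of type $0$, concatenate the nine paths going up the left column, down the middle one and up the right one. In type $1$ use the mirror image. The endpoints of the paths in $k$-squares have measure at most $2\cdot9^{-k}$, so the union $P$ of all the paths is $2$-regular a.e.

The graph $P$ has no measurable consistent orientation. Indeed, let $o(x)\in\Z^2$ be the step from $x$ to its successor in such an orientation. In a $(k+1)$-square of type $0$, the lower left and central $k$-squares carry translates of the same path, traversed in opposite directions. Hence $o(x)\neq o((3^k,3^k)\cdot x)$ on a set of measure at least $(1-2\cdot9^{-k})/18$. But $(3^k,3^k,0)\to0$ in $X_0$, and translation is continuous in $L^1$, a contradiction.

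For $N\geq1$, let $\Z^2$ act on $X_N=X_0\times\{0,\dots,2N-1\}^2$ by addition in the second factor, with the carry acting on $X_0$. Replace each edge $\{x,x'\}$ of $P$ by the straight path of length $2N$ from $(x,0)$ to $(x',0)$. The resulting graph $P_N$ is $2$-regular a.e., and its vertices $(x,i,j)$ are split into two sides by the parity of $i+j$.

A perfect matching of $P_N$ matches exactly one endpoint of each subdivided edge into that edge, so it orients $P$ consistently. Thus $P_N$ has no measurable perfect matching. Also, two vertices of $P_N$ which differ by a vector of sup-norm at most $N$ are at distance at most $4N$ in $P_N$.

Now let $\Gamma=\Z^2\times\Gamma'$ and fix a free pmp action of $\Gamma'$ on a space $Y$. Choose $Y_N\subseteq Y$ of positive measure, disjoint from its translates by nontrivial elements of length at most $N$. Let $X$ be the disjoint union of the spaces $X_N\times Y$, with weights $2^{-N}$. Let $A$ and $B$ be the unions over $N$ of the products with $Y_N$ of the two sides of $P_N$. They satisfy the Hall condition, witnessed by the standard generators of $\Z^2$ and their inverses.

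Suppose they were measurably equidecomposable a.e. For large $N$, the equidecomposition would use on $X_N\times Y_N$ only elements of $\Z^2$ of sup-norm at most $N$. By Fubini's theorem and Lemma \ref{paths}, $P_N$ would have a measurable set of edges with odd degrees a.e. In a $2$-regular graph such a set is a perfect matching, a contradiction.
\end{proof}

\section{An interval translation map}\label{sec:itm}

Put $D=100$. Choose $q\in(0,\frac13)$ with $3q=1-q^D+q^{D+1}$, and let $\rho=q^D$. Then $1-\rho=(3-\rho)q$, and so $q>\frac14$. Partition $[0,1]$ into the \emph{branches}
$$I_0=[0,\rho),\qquad I_1=[q,1],\qquad I_i=[q^i,q^{i-1})\quad(2\leq i\leq D).$$
Put $s_0=1-\rho$ and $s_i=-q^i$ for $1\le i\le D$. Define $f:[0,1]\to[0,1)$ by $f(x)=x+s_i$ on $I_i$. Let $c$ be the indicator function of $I_1$, and let
$$V=\{0\}\cup\{q^{i-1}(1-\rho)-jq^i:1\leq i\leq D,\ 0\leq j\leq2\}\subseteq[0,1-\rho].$$
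Orbits under $f$ are always forward orbits.

\begin{lemma}\label{renorm}
For $x\in[0,1)$, the orbit of $\rho x$ first returns to $[0,\rho)$ at the point $\rho f(x)$, after at most $2D+2$ steps. The points visited before the return lie in $\rho x+V$, and exactly $2+c(x)$ of them lie in $I_1$.
\end{lemma}

\begin{proof}
Put $y_i=\rho x+q^{i-1}(1-\rho)=\rho(x-q^i)+3q^i$, so that $f(\rho x)=y_1$. Suppose $1\le i\leq D$ and $x<q^{i-1}$. Then $y_i$ and $y_i-q^i$ lie in $I_i$, so
$$f^2(y_i)=y_{i+1}=\rho(x-q^i)+q^i.$$
If $x\geq q^i$, this point is in $I_i$ too, and the next point is $\rho(x-q^i)=\rho f(x)$. Otherwise we continue with $i+1$. If $x<q^D$, we arrive at $y_{D+1}=\rho(x+1-\rho)=\rho f(x)$.
\end{proof}

Define the compact set
$$K=\Big\{\sum_{k\geq0}\rho^kv_k:v_k\in V\Big\}\subseteq[0,1].$$
Below, dimension means upper box dimension. It is subadditive under products and sums, and Lipschitz maps do not increase it. The set $K$ is covered by $301^k$ intervals of length $\rho^k\le3^{-100k}$, and $301<3^6$. Hence $K$ has dimension less than $0.06$.

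\begin{lemma}\label{attractor}
The map $f$ has the following properties.
\begin{itemize}
\item[(a)] For each $k$ there is $N_k$ such that every orbit enters $[0,\rho^k)$ within $N_k$ steps. From then on it stays in $K+[0,\rho^k)$.
\item[(b)] All limit points of orbits lie in $K$. A point outside $K$ has finitely many iterated preimages.
\item[(c)] The points $u_j=f^j(0)$, $j\ge0$, are distinct, belong to $K\cap\Z[q]$, and lie in the closure of every orbit. In particular, $f$ has no periodic points.
\end{itemize}
\end{lemma}

\begin{proof}
Since $q>\frac14$, every orbit enters $[0,\rho)$ within $3D$ steps. Lemma \ref{renorm} and induction give the numbers $N_k$. They also show that the orbit of a point of $[0,\rho^k)$ lies in $V+\rho V+\dots+\rho^{k-1}V+[0,\rho^k)$. As $0\in V$, this proves (a). Part (b) follows, because $f$ is finite-to-one and a point outside $K$ is outside $K+[0,\rho^k)$ for some $k$.

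By (a), the orbit of $0$ lies in $K$. By Lemma \ref{renorm} it contains all the points $\rho^k(1-\rho)$, so it is infinite and the $u_j$ are distinct. Finally, every orbit contains points arbitrarily close to $0$, and every iterate of $f$ is right-continuous at $0$.
\end{proof}

\begin{lemma}\label{cocycle}
Let $W\subseteq[0,1]$ have positive measure and $f(W)\subseteq W$. There is no measurable $\sigma:W\to\Z/2\Z$ with $\sigma(f(x))=\sigma(x)+c(x)$ a.e.
\end{lemma}

\begin{proof}
Suppose $\sigma$ exists. After removing a null set, we may assume that $1\notin W$ and that the equation holds everywhere on $W$. By Lemma \ref{renorm}, the function $x\mapsto\sigma(\rho x)$ solves the same equation on $\{x\in[0,1):\rho x\in W\}$. Put $J_i=[q^i,q^{i-1})$ for all $i\geq1$. By induction, for $x\in W\cap J_i$ we have $x-q^i\in W$ and
\begin{equation}\label{flip}
\sigma(x-q^i)\neq\sigma(x)\quad\text{if and only if}\quad i\equiv1\pmod D.\tag{$*$}
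\end{equation}

Let $x_0\in W\setminus\Z[q]$ be a density point of a level set of $\sigma$. Define $x_{m+1}=x_m-q^{i_m}$, where $x_m\in J_{i_m}$. Then $x_m$ is positive and tends to $0$, so $i_m\to\infty$. By induction, the points with the same first $m$ indices as $x_0$ form an interval, and translation by $x_m-x_0$ maps it onto an interval $[0,\ell_m)$. Here $0<\ell_m\leq q^{i_{m-1}-1}\to0$.

By (\ref{flip}), this translation maps points of $W$ into $W$ and changes $\sigma$ by a constant. Thus $\sigma$ is defined and constant on a subset of $[0,\ell_m)$ whose relative measure tends to $1$. Choose $k$ with $\rho^k\leq\ell_m<\rho^{k-1}$. The interval $J_{kD+1}=[q\rho^k,\rho^k)$ has length at least $(1-q)\rho\ell_m$, and both it and its translate by $-q\rho^k$ lie in $[0,\ell_m)$. For large $m$ this contradicts (\ref{flip}).
\end{proof}

\section{Paths of positive measure}

Fix $n\ge1$ and identify $\R$ with the first coordinate axis of $\R^n$. For $w=(x,y)\in[0,1]\times\R^{n-1}$ put $F(w)=(f(x),y)$ and $c(w)=c(x)$. For $n=1$ the second factor is a point, of measure $1$.

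The set $K+K-K-K$ is null in $\R$ and $\Z[q]$ is countable. So we can fix $\theta_1,\theta_2,\theta_3\in(0,1)$ such that
\begin{equation}\label{indep}
\theta_1a_1+\theta_2a_2+\theta_3a_3\notin K+K-K-K\quad\text{for }0\neq(a_1,a_2,a_3)\in\Z[q]^3.\tag{$**$}
\end{equation}
Put
$$\Lambda=\sum_{l=1}^3\theta_l\Z[q],\qquad Q=K+\sum_{l=1}^3\theta_lK,\qquad Q^*=\{w\in\R^n:|w|\in Q\}.$$
The set $Q\subseteq[0,4]$ has dimension less than $0.24$. The set $Q^*$ contains all orthogonal images of $Q$ and has dimension less than $n-1+0.24$.

Call a compact set $X\subseteq\R^n$ \emph{sparse} if the difference set $X-Q^*$ is nowhere dense. Translates, closed subsets and finite unions of sparse sets are sparse.

\begin{lemma}\label{prune}
For each $r\in(0,1)$ there is a closed set $C$ with null boundary, contained in
$$C_0=\big([0,1]\cap(K+[0,r])\big)\times[0,r]^{n-1},$$
such that $W=\{w\in C:F^j(w)\in C\text{ for all }j\}$ is compact, $W$ has positive measure, and $W+Q$ is sparse.
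\end{lemma}

\begin{proof}
The set $C_0$ is a finite union of boxes. Choose $k$ with $\rho^k\leq r$. By Lemma \ref{attractor}(a), orbits starting in $C_1=[0,\rho^k)\times[0,r]^{n-1}$ stay in $C_0$.

Put $Y=Q^*-Q$. The sets $Y$ and $Y-K$ have dimension less than $n$, so they are null. By Fubini's theorem, a.e.\ $p\in\R^n$ has the property that $K\times\{y\}$ misses $p+Y+\Z[q]$ for a.e.\ $y$. Take a dense sequence $(p_m)_{m\geq1}$ of such points. Let $\Phi_m$ be the finite set of sums of at most $N_m$ of the numbers $s_i$, with repetitions allowed and including $0$. Put $Y_m=p_m+Y+\Phi_m$.

The set $Y_m$ is compact and null, so the orbit of a.e.\ $(x,y)\in C_1$ misses it. The limit points of this orbit lie in $K\times\{y\}$, so a.e.\ orbit has positive distance from $Y_m$. Choose $\varepsilon_m>0$ so that the points whose orbits come within $\varepsilon_m$ of $Y_m$ make up less than a $2^{-m-1}$ fraction of $C_1$. We may also require that the set of points at distance exactly $\varepsilon_m$ from $Y_m$ is null. Put
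$$U_m=\{(x,y):|x|<\rho^m,\ \operatorname{dist}((x,y),Y_m)<\varepsilon_m\},\qquad C=C_0\setminus\bigcup_mU_m.$$
The boundary of $C$ is covered by the boundaries of $C_0$ and of the $U_m$, together with $\{x=0\}$. So it is null. The set $W$ contains at least half of $C_1$.

If $w\in p_m+Y$ has first coordinate in $[0,1]$, then one of its iterates lies in $Y_m$ and has first coordinate in $[0,\rho^m)$. This iterate is in $U_m$. Hence $W$ misses $p_m+Y$, that is, $p_m\notin W-Y=W+Q-Q^*$ for every $m$.

It remains to show that $W$ is closed. Let $(x_i,y_i)\in W$ converge to $(x,y)$. By Lemma \ref{attractor}(c), all points $(u_j,y_i)$ lie in $C$, and hence so do all $(u_j,y)$. The discontinuities of $f$ are $q,\dots,q^D$, and $f$ maps them to $0$. Up to and including its first visit to a discontinuity, the orbit of $(x,y)$ consists of limits of points of $C$. After such a visit it consists of the points $(u_j,y)$. Thus $(x,y)\in W$.
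\end{proof}

For each $r$ fix such sets $C$ and $W$. Note that $F(W)\subseteq W$. The \emph{children} of $w\in W$ are its $F$-preimages in $W$, and there is at most one in each branch.

We define a directed graph $\G$ on $W\times\{0,\dots,D+1\}$. For $w\in W$ and $0\leq i\leq D$, the \emph{$i$-th slot} of $w$ is the ordered pair
$$(v,v')=\begin{cases}((w,i),(w,i+1))&\text{if }c(w)=0,\\((w,i+1),(w,i))&\text{if }c(w)=1.\end{cases}$$
If $w$ has no child in the $i$-th branch, this slot contributes the edge $v\to v'$. If it has such a child $w'$, the slot contributes instead the two edges
$$v\to(w',0)\qquad\text{and}\qquad(w',D+1)\to v'.$$

Every vertex has one incoming and one outgoing edge, with the following exceptions. If $c(w)=1$, then $(w,D+1)$ is a \emph{source}, with two outgoing edges, and $(w,0)$ is a \emph{sink}, with two incoming edges. So the underlying graph is $2$-regular. It has no triangles: each fibre over a point of $W$ spans a subgraph of a path, the edges between two fibres are disjoint, and $F$ has no periodic points.

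\begin{lemma}\label{noparity}
There is no measurable set $E$ of edges of $\G$ such that, almost everywhere, the vertices of odd degree in $E$ are exactly the sources and sinks.
\end{lemma}

\begin{proof}
Suppose $E$ exists. For a.e.\ $w\in W$, the set consisting of $w$ and its iterated preimages is finite, by Lemma \ref{attractor}(b). The vertices over this set include an even number of sources and sinks. Exactly two edges leave this set of vertices, namely those joining $(w,0)$ and $(w,D+1)$ to the fibre over $F(w)$. So both of these edges are in $E$ or neither is. Put $\sigma_0(w)=1$ in the first case and $\sigma_0(w)=0$ in the second.

Each slot of $w$ now has a value in $\Z/2\Z$, recording whether its edges belong to $E$. The degrees at $(w,1),\dots,(w,D)$ are even, so all slots of $w$ have the same value. The degree at $(w,0)$ shows that this value is $\sigma_0(w)+c(w)$. Hence $\sigma_0(w')=\sigma_0(w)+c(w)$ for each child $w'$ of $w$.

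The function $\sigma=\sigma_0+c$ therefore satisfies $\sigma\circ F=\sigma+c$ a.e.\ on $W$. By Fubini's theorem, this contradicts Lemma \ref{cocycle}.
\end{proof}

\section{Separating the paths}

We now draw $\G$ in $\R^n$, using the directions $\theta_1,\theta_2,\theta_3$ to keep its edges apart.

\begin{definition}
A \emph{frame} consists of finitely many disjoint closed intervals with rational endpoints whose interiors cover $K$, together with an injection $\iota$ from the set of colours to $\N$. A \emph{colour} is a pair consisting of one of these intervals and a number in $\{0,\dots,D+1\}$.
\end{definition}

There are countably many frames. Fix one, and let $r$ be so small that its intervals cover $K+[0,r]$. The colour of a vertex $v=(w,j)$ consists of the interval containing the first coordinate of $w$ and the number $j$. Write $\iota(v)$ for the value of $\iota$ on this colour. Let
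$$H=\{\theta_1u_{j_1}+\theta_2u_{j_2}+\theta_3u_{j_3}:0\le j_1,j_2,j_3\leq\max\iota\}\subseteq\Lambda.$$
By (\ref{indep}), an element of $H$ determines its three indices.

For an edge $e$ with endpoints $v=(w,j)$ and $v'=(w',j')$, let $H(e)$ consist of the elements of $H$ with at least two of their three indices in $\{\iota(v),\iota(v')\}$. Put
$$L(e)=\{w,w'\}+H(e),\qquad p(v)=w+(\theta_1+\theta_2+\theta_3)u_{\iota(v)}.$$
The finite set $L(e)$ contains $p(v)$ and $p(v')$. The index triples of $H(e)$ fill the axis-parallel segments through the points of $\{\iota(v),\iota(v')\}^3$. Therefore $L(e)$ is connected by steps from
$$\Sigma=\{0\}\cup\{\pm s_i,\ \pm\theta_ls_i:0\leq i\leq D,\ 1\leq l\leq3\}.$$
It is important that $\Sigma$ depends neither on the frame nor on $r$.

Say that the frame \emph{resolves} a finite set $T\subseteq\R^n$ if the following holds for all sufficiently small $r$: the map $p$ is injective, and whenever $t\in T$ and $L(e)+t$ meets $L(e')$, the edges $e$ and $e'$ have a common vertex.

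\begin{lemma}\label{resolve}
Every finite set $T\subseteq\R^n$ is resolved by some frame.
\end{lemma}

\begin{proof}
Let $T'=T\cap(K-K+\Lambda)$. By (\ref{indep}), each $t\in T'$ has a unique representation
$$t=k_t+\sum_l\theta_la_{t,l},\qquad k_t\in K-K,\quad a_{t,l}\in\Z[q].$$
Put $S_0=\{0,\pm s_0,\dots,\pm s_D\}$. As $K$ is compact and nowhere dense, we can choose the intervals of the frame shorter than every nonzero number $|k_t+s+s'|$ with $t\in T'$ and $s,s'\in S_0$. As the $u_j$ are distinct, we can then choose $\iota$ so that $u_i-u_{i'}\neq a_{t,l}$ for all distinct $i,i'$ in its range, all $t\in T'$ and all $l$.

The set $W-W$ lies within distance $r\sqrt n$ of the compact set $K-K$, and $H$ is finite. So for small $r$, all $t\in T\cup\{0\}$ and all $h,h'\in H$,
$$t+h-h'\in W-W\quad\text{implies}\quad t+h-h'\in K-K.$$
For $t=0$, together with (\ref{indep}), this shows that $w+h$ determines $w\in W$ and $h\in H$. Hence $p$ is injective.

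Suppose that $w+h+t=w'+h'$, where $t\in T$, $h\in H(e)$, $h'\in H(e')$, and $w,w'$ are the $W$-coordinates of endpoints of $e,e'$, respectively. Then $t\in T'$, and uniqueness gives
$$w'-w=k_t,\qquad h'-h=\sum_l\theta_la_{t,l}.$$
Two $2$-element subsets of $\{1,2,3\}$ intersect. So for some $l$, the $l$-th index of $h$ is $\iota(v)$ for an endpoint $v$ of $e$, and the $l$-th index of $h'$ is $\iota(v')$ for an endpoint $v'$ of $e'$. Thus $u_{\iota(v')}-u_{\iota(v)}=a_{t,l}$, which forces $v$ and $v'$ to have the same colour.

The $W$-coordinates of $v$ and $v'$ differ by $k_t+s+s'$ for some $s,s'\in S_0$, and their first coordinates lie in the same interval of the frame. Hence this difference is zero and $v=v'$.
\end{proof}

Let $L=\bigcup_eL(e)$, a Borel set contained in $Q+[0,r]^n$. Let $L^+$ and $L^-$ be the images under $p$ of the sources and of the sinks. Put
$$A_L=L\cup(L^++20),\qquad B_L=L\cup(L^-+20).$$
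These unions are disjoint. Write $\pr$ for the map which subtracts $20$ from points with first coordinate greater than $10$ and fixes all other points.

\begin{lemma}\label{block}
Suppose the frame resolves a finite set $T\ni0$, and $r$ is sufficiently small for this.
\begin{itemize}
\item[(a)] The sets $L^\pm$ are compact, $\overline L$ is sparse, and $\overline L\setminus L$ is null.
\item[(b)] There is a $2$-regular bipartite Borel multigraph between $A_L$ and $B_L$ whose edges are given by translations from $\Sigma\cup\{\pm20\}$.
\item[(c)] There is no measurable bijection $\varphi$ between conull subsets of $A_L$ and $B_L$ such that $\pr(\varphi(a))-\pr(a)\in T$ for all $a$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) The set $W$, the branch $I_1$ and the intervals of the frame are compact. Hence so are $L^\pm$. Also $\overline L\subseteq W+Q$, so $\overline L$ is sparse.

For $w\in W$, the point $w-s_i$ is a child of $w$ in the $i$-th branch if and only if it belongs to $C\cap(I_i\times\R^{n-1})$. Consequently, the sets $H(e)$ for the edges $e$ meeting the fibre over $w$ are determined by the membership of $w$ in finitely many sets with null boundary. So $L$ is a finite union of translates of sets $W\cap Y$ with $\partial Y$ null. As $W$ is closed, $\overline{W\cap Y}\setminus(W\cap Y)\subseteq\partial Y$.

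(b) For each edge $e=(v\to v')$ choose, in a Borel way, a simple path in $L(e)$ from $p(v)$ to $p(v')$ with steps in $\Sigma$. Since $0\in T$ and $\G$ is $2$-regular without triangles, each point $x\in L$ lies on at most two of these paths. So the number $d(x)$ of steps leaving $x$ is at most $2$, as is the number of steps entering $x$. The first number minus the second is $2$ on $L^+$, $-2$ on $L^-$ and $0$ elsewhere.

Each step $x\to x'$ gives an edge from $x\in A_L$ to $x'\in B_L$. In addition, we add
\begin{itemize}
\item two edges from $x+20\in A_L$ to $x\in B_L$, for $x\in L^+$,
\item two edges from $x\in A_L$ to $x+20\in B_L$, for $x\in L^-$,
\item $2-d(x)$ edges from $x\in A_L$ to $x\in B_L$, for all other $x\in L$.
\end{itemize}
Now all degrees equal $2$.

(c) Suppose $\varphi$ exists. Remove a Borel null set, invariant under the countable group generated by $\Sigma$, $T$ and $20$, outside which $\varphi$ is a Borel bijection. This removes a null set of whole components of $\G$.

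For $x\in L$ let $\pi(x)$ be an endpoint of an edge $e$ with $x\in L(e)$. Make this choice in a Borel way, and use the same choice in $A_L$ and in $B_L$. For a source or sink $v$ put $\pi(p(v)+20)=v$. Then $\pi$ is finite-to-one on the disjoint union of $A_L$ and $B_L$, and $|\pi^{-1}(v)|$ is odd exactly at the sources and sinks. Since the frame resolves $T$, the vertices $\pi(a)$ and $\pi(\varphi(a))$ are at distance at most $2$ in the underlying graph. Lemma \ref{paths} now contradicts Lemma \ref{noparity}.
\end{proof}

\section{Gardner's conjecture}\label{sec:gardner}

It remains to place countably many translates of the sets $\overline L$ so that every finite set of isometries leaves a suitable one of them isolated.

\begin{lemma}\label{generic}
For a.e.\ $(z_1,\dots,z_k)\in(\R^n)^k$, the set $Z_0=\{0,z_1,\dots,z_k\}$ has the following properties. The sets $z+Q$ with $z\in Z_0$ are pairwise disjoint. For every isometry $g$, there are at most two $z\in Z_0$ such that $g(z+Q)$ meets $z'+Q$ for some $z'\in Z_0\setminus\{z\}$.
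\end{lemma}

\begin{proof}
Let $\Delta(z,z')$ be the set of distances between points of $z+Q$ and points of $z'+Q$. It has dimension less than $0.48$. If $\Delta$ is any such set and $z'$ is fixed, then the points $z$ for which $\Delta(z,z')$ meets $\Delta$ lie in
$$z'+Q-Q+\{w:|w|\in\Delta\}.$$
This set has dimension less than $n-1+0.96$, so it is null.

The symmetric difference of two different $2$-element subsets of $Z_0$ contains one of the $z_i$. So by Fubini's theorem, for a.e.\ tuple, the sets $\Delta(z,z')$ for the different $2$-element subsets are pairwise disjoint. Likewise they are disjoint from $\Delta(0,0)$. Since $0\in\Delta(0,0)$, the first property follows.

Suppose $g(z+Q)$ meets $z'+Q$ and $g(y+Q)$ meets $y'+Q$, where $z'\neq z$, $y'\neq y$ and $y\neq z$. As $g$ preserves distances, $\Delta(z,y)$ meets $\Delta(z',y')$. Thus $\{z,y\}=\{z',y'\}$, and so $y=z'$. Given $z$ and $z'$, there is therefore at most one such $y$.
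\end{proof}

Let $\mathcal T_m$ be the compact set of isometries $w\mapsto Rw+t$ such that $|t|\leq m$ and either $R=I$ or $\|R-I\|\geq1/m$. These sets increase and cover the isometry group. Write $Q_\eta$ for the closed $\eta$-neighbourhood of $Q$ in $\R^n$.

\begin{lemma}\label{place}
Let $X$ be sparse, $m\geq1$ and $\delta>0$. There are $\eta>0$ and a finite set $Z$ of nonzero vectors of length less than $\delta$ such that:
\begin{itemize}
\item[(a)] the sets $z+Q_\eta$ with $z\in Z$ are disjoint from each other, from $Q_\eta$ and from $X$,
\item[(b)] for every $T\subseteq\mathcal T_m$ with $|T|\leq m$ there is $z\in Z$ such that, for each $g\in T$, the set $g(z+Q_\eta)$ misses $X$, $Q_\eta$ and all $z'+Q_\eta$ with $z'\in Z\setminus\{z\}$. It also misses $z+Q_\eta$ unless $g$ is a translation.
\end{itemize}
\end{lemma}

\begin{proof}
We treat $T$ as a point of the compact space $(\mathcal T_m)^m$. Call $z$ \emph{good} for $T$ if, for each $g\in T$, the set $g(z+Q)$ misses $X$ and, unless $g$ is a translation, misses $z+Q$. The set of good pairs $(T,z)$ is open, because the translations form a clopen subset of $\mathcal T_m$.

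For fixed $T$ the good points are dense. Indeed, let $g(w)=Rw+t$. If $g(z+Q)$ meets $X$, then $g(z)$ lies in the nowhere dense set $X-Q^*$. If $g(z+Q)$ meets $z+Q$, then $(R-I)z+t\in Q-RQ$. The compact set $Q-RQ$ has dimension less than $1$, so it contains no segment. Thus, for $R\neq I$, such points $z$ form a closed set with empty interior.

By compactness there are finitely many open balls in $\{|z|<\delta\}$ such that, for every $T$, one of the balls consists of points good for $T$. Choose $2m+1$ points in each ball, and let $Z$ be the set of all chosen points. We can do this so that $Z\cup\{0\}$ satisfies Lemma \ref{generic} and each $z\in Z$ lies in the dense open set of points for which $z+Q$ misses $X$.

Given $T$, at least $2m+1$ points of $Z$ are good. By Lemma \ref{generic}, for at most $2m$ of them does some $g(z+Q)$ with $g\in T$ meet a set $z'+Q$ with $z'\in(Z\cup\{0\})\setminus\{z\}$. So (a) and (b) hold with $Q$ in place of $Q_\eta$. They assert that certain compact sets are disjoint. Hence each $T$ has a neighbourhood on which they hold for one $\eta>0$, and compactness gives a single $\eta$.
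\end{proof}

\begin{proof}[Proof of Theorem \ref{gardner}]
List the frames which resolve $\{0\}$ in a sequence in which each of them appears infinitely often. Start with $X_0=\emptyset$ and $\delta_0=1$.

At stage $m\geq1$, apply Lemma \ref{place} to $X_{m-1}$, $m$ and $\delta_{m-1}/2$, obtaining $Z_m$ and $\eta_m$. Put $\delta_m=\min(\eta_m,\delta_{m-1}/2)$. Choose $r_m<\delta_m/\sqrt n$ so small that Lemma \ref{block} applies to the $m$-th frame and $\{0\}$. Let $L_m$ and $L_m^\pm$ be the resulting sets. Call the sets $z+\overline{L_m}$ with $z\in Z_m$ the \emph{blocks} of stage $m$, and let $X_m$ be the union of $X_{m-1}$ with these blocks. The set $X_m$ is sparse, so the construction continues.

A block of stage $m$ lies both in $z+Q_{\eta_m}$ and in $Q_{\delta_{m-1}}$. Thus the blocks are disjoint from each other and from $Q$, and all blocks of stages after $m$ lie in $Q_{\delta_m}\subseteq Q_{\eta_m}$. As $\delta_m\to0$, the sets
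$$M=Q\cup\bigcup_mX_m,\qquad M^\pm=Q\cup\bigcup_m\bigcup_{z\in Z_m}(z+L_m^\pm)$$
are compact. They lie in $Q_1$. Put
$$A=M\cup(M^++20),\qquad B=M\cup(M^-+20).$$

The sets $z+A_{L_m}$ are disjoint subsets of $A$, the sets $z+B_{L_m}$ are disjoint subsets of $B$, and $A$ and $B$ have the same remaining points. Take the translated multigraphs from Lemma \ref{block}(b), and join each remaining point to itself by two edges. We get a $2$-regular bipartite Borel multigraph between $A$ and $B$, whose edges are given by translations from the finite set $\Sigma\cup\{\pm20\}$.

Its components are even cycles and bi-infinite paths, so it has a perfect matching. This proves (1). Numbering the two edges at each vertex in a Borel way turns the edges into a Borel bijection from $A\times\{0,1\}$ to $B\times\{0,1\}$. This proves (2).

For (3), suppose $\varphi$ is a measurable bijection between conull subsets of $A$ and $B$, given piecewise by finitely many isometries. Let $T$ consist of the identity and all compositions $t\circ g^{\pm1}\circ t'$, where $g$ is one of these isometries and $t,t'$ are translations by $0$ or $\pm20$. Let $T_0$ be the set of vectors of the translations in $T$.

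By Lemma \ref{resolve}, some frame resolves $T_0$. It also resolves $\{0\}$, so it is used at infinitely many stages. Choose such a stage $m$ so late that $T\subseteq\mathcal T_m$, $|T|\leq m$, and $r_m$ is small enough for Lemma \ref{block} to apply to $T_0$. Let $z\in Z_m$ be given for $T$ by Lemma \ref{place}(b).

Take $a\in z+A_{L_m}$ in the domain of $\varphi$. Then $\pr(\varphi(a))=g(\pr(a))$ for some $g\in T$, and this point belongs to $M$. By the choice of $z$, it lies neither in $Q$, nor in an earlier block, nor in another block of stage $m$, nor in a later block. So it lies in $z+\overline{L_m}$, and $g$ is a translation. Since $\overline{L_m}\setminus L_m$ is null, $\varphi(a)\in z+B_{L_m}$ for a.e.\ such $a$.

The same argument applies to $\varphi^{-1}$. Hence, after translating by $-z$, the map $\varphi$ restricts to a measurable bijection between conull subsets of $A_{L_m}$ and $B_{L_m}$ with $\pr(\varphi(a))-\pr(a)\in T_0$. This contradicts Lemma \ref{block}(c).
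\end{proof}

\end{document}
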